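\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ch}{ch}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\Z}{\mathscr{Z}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

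\title[Twisted partners of holomorphic symplectic varieties]{Twisted Fourier--Mukai Partners and the Holonomy of Holomorphic Symplectic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Beauville--Bogomolov decomposition for twisted derived equivalences of projective holomorphic symplectic varieties with arbitrary fundamental group. In $K$-theory, every such equivalence is the composite of a transform along the abelian factor and a fiberwise equivalence over a flat base. As applications, we classify the twisted Fourier--Mukai partners of symplectic quotients of abelian varieties, and we show that the twisted derived category of a symplectic variety determines its holonomy representation.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety with trivial canonical bundle, let $\alpha\in\Br(X)$, and let $\D(X,\alpha)$ be the bounded derived category of twisted coherent sheaves. By the Beauville--Bogomolov theorem \cite{Bea},
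\[X=(A\times W)/G,\]
where $A$ is an abelian variety, $W$ is simply connected, and the finite group $G$ acts freely and diagonally. We take this presentation to be minimal: no $g\neq1$ acts by a translation on $A$ and trivially on $W$. We call $X$ \textbf{symplectic} if it has an everywhere nondegenerate holomorphic $2$-form. In that case $W$ is a product of hyperk\"ahler (that is, irreducible symplectic) varieties.

Fix a $\mu_r$-gerbe lifting $\alpha$, so that twisted sheaves have rational Chern characters. Its pullback to $A\times W$ is an exterior product of gerbes, with Brauer classes $\alpha_A$ and $\alpha_W$. For an abelian subvariety $S\subset A$ and $\delta\in NS(S)_{\mathbb Q}$, let $M_{(S,\delta)}$ be the moduli space of simple semi-homogeneous $\alpha_A$-twisted vector bundles of slope $\delta$ on translates of $S$. Building on \cite{dJO}, Li \cite[Section 6]{Li} proves that $M_{(S,\delta)}$ is an abelian variety isogenous to $A$, that the universal sheaf induces a twisted derived equivalence, and that every twisted Fourier--Mukai partner of $(A,\alpha_A)$ arises in this way. Our results are stated in terms of the following equivariant version of his construction.

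\begin{definition}\label{def}
A pair $(S,\delta)$ is \textbf{invariant} if $G$ fixes the class $[S]e^\delta\in H^*(A,\mathbb Q)$. Then $G$ acts on $M=M_{(S,\delta)}$. We write $G_0$ for the kernel of this action and put $\bar G=G/G_0$. The \textbf{dual orbifold} is
\[X^\flat=[(M\times W)/G].\]
\end{definition}

The dual orbifold fibers over $[M/\bar G]$ with fiber $[W/G_0]$. It comes with a Brauer class $\alpha^\flat$ and an equivalence $T\colon\D(X^\flat,\alpha^\flat)\to\D(X,\alpha)$ (Proposition \ref{dual}).

Throughout, $Y$ is a smooth projective complex variety, $\beta\in\Br(Y)$, and equivalences are exact and $\C$-linear. The next three subsections contain our results.

\subsection{Twisted Fourier--Mukai Partners of Symplectic Varieties}
The first theorem reduces the determination of the partners of a symplectic variety to an equivariant problem on its simply connected factor.

\begin{theorem}[Section \ref{sec:partners}]\label{main}
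Let $X$ be symplectic and let $\Phi\colon\D(Y,\beta)\to\D(X,\alpha)$ be an equivalence. Then there exist
\begin{enumerate}
\item an invariant pair $(S,\delta)$ such that $\bar G$ acts freely on $M=M_{(S,\delta)}$;
\item an \'etale locally trivial fibration $Y\to N:=M/\bar G$ whose fiber is a product of hyperk\"ahler varieties;
\item an equivalence $\Theta\colon\D(Y,\beta)\to\D(X^\flat,\alpha^\flat)$ given by a kernel on $Y\times_NX^\flat$.
\end{enumerate}
Moreover, the kernels of $\Phi$ and $T\circ\Theta$ have the same class in the twisted Grothendieck group of $Y\times X$.
\end{theorem}

Conversely, data as in (1)--(3) make $(Y,\beta)$ a partner of $(X,\alpha)$. When $W$ is a point, the description becomes a list.

\begin{theorem}[Section \ref{sec:partners}]\label{flat}
Let $X=A/G$ be symplectic. Up to isomorphism, the twisted Fourier--Mukai partners of $(X,\alpha)$ are exactly the pairs $(M_{(S,\delta)}/G,\alpha^\flat)$, where $(S,\delta)$ is invariant and $G$ acts freely on $M_{(S,\delta)}$.
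\end{theorem}

\begin{example}\label{ex}
Let $A_1,A_2,A_3$ be abelian surfaces with points $a_i$ of order $2$. Let $G=(\mathbb Z/2)^2$ act on their product by
\[(x,y,z)\mapsto(x+a_1,-y,-z),\qquad(x,y,z)\mapsto(-x,y+a_2,-z+a_3).\]
The quotient $X$ is symplectic and $b_1(X)=0$. The twisted partners of $(X,0)$ are the varieties $(M_1\times M_2\times M_3)/G$, where $M_i$ is a moduli space of semi-homogeneous sheaves on $A_i$ on which translation by $a_i$ acts nontrivially.
\end{example}

\subsection{Derived Invariance of Holonomy}
Let $\mathrm{Hol}(X)\subset\mathrm{GL}_n(\C)$, with $n=\dim X$, be the full holonomy group of a Ricci-flat K\"ahler metric.

\begin{theorem}[Section \ref{sec:hol}]\label{hol}
If $X$ is symplectic and $\D(X,\alpha)\cong\D(Y,\beta)$, then $Y$ is symplectic, and $\mathrm{Hol}(X)$ and $\mathrm{Hol}(Y)$ are conjugate in $\mathrm{GL}_n(\C)$. In particular, the Beauville--Bogomolov factors of $X$ and $Y$ can be matched by type and dimension.
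\end{theorem}

\begin{remark}
Huybrechts and Nieper-Wi{\ss}kirchen \cite{HN} began the study of this problem. They showed that being abelian or hyperk\"ahler is a derived invariant, and they compared products of hyperk\"ahler varieties. For general symplectic varieties, Taelman \cite{Tae} proved the invariance of the LLV algebra, and Leijnse \cite{Lei} deduced the invariance of Hodge structures in many cases. Abuaf \cite[Proposition 3.5]{Abu2} showed that an untwisted partner is symplectic and has the same Hodge numbers. Twisted equivalences of abelian varieties are also treated in \cite{Lan}.
\end{remark}

\subsection{Varieties with Calabi--Yau Factors}
The fibration on $Y$ exists under the following weaker hypothesis, which puts no condition on $W$:
\begin{equation}\tag{$*$}\label{star}
A\text{ has a $G$-invariant holomorphic symplectic form.}
\end{equation}

\begin{theorem}[Section \ref{sec:fib}]\label{fib}
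Assume \eqref{star} and $\D(X,\alpha)\cong\D(Y,\beta)$. Then there are an invariant pair $(S,\delta)$, an \'etale $\bar G$-cover $Y_1\to Y$, and a smooth surjective $\bar G$-equivariant morphism $Y_1\to M_{(S,\delta)}$ with connected fibers.
\end{theorem}

The classification for abelian varieties rests on the connected group of autoequivalences \cite{Rou,Ols}. In Example \ref{ex} this group is trivial, and there is no evident reason for an equivalence to lift to the cover $A\times W$. We use deformations instead. Hodge theory shows that the class of $\Phi(\OO_y)$ singles out a dual orbifold. We then deform $M$, together with its gerbe, so generically that every twisted sheaf on it has finite support, and we show that $Y$ and the equivalence follow. On the generic fiber the support of the kernel is forced to define a fibration, which we specialize back. The idea of deforming a kernel to a non-algebraic generic fiber is due to Huybrechts, Macr\`i and Stellari \cite{HMS}, who applied it to K3 surfaces.

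\begin{remark}
The method needs \eqref{star}. It does not decide whether a Calabi--Yau threefold covered by an abelian variety can have a simply connected partner.
\end{remark}

\section{Hochschild Structures}\label{sec:hh}

From now on we fix an equivalence $\Phi\colon\D(Y,\beta)\to\D(X,\alpha)$ and a $\mu_r$-lift of $\beta$. By \cite{CS}, $\Phi$ has a kernel. Comparing Serre functors shows that $Y$ has dimension $n$ and trivial canonical bundle. Put $q=\dim A$.

\subsection{The Action on Cohomology}
For $Z=X$ or $Y$, let $HT^k(Z)=\bigoplus_{i+j=k}H^i(Z,\wedge^jT_Z)$. This algebra acts on $H^*(Z,\C)$ by wedge product and contraction, and $H^*(Z,\C)$ is a free module of rank one, generated by a holomorphic volume form $\Omega$. We use two standard facts.
\begin{enumerate}
\item The Hochschild--Kostant--Rosenberg isomorphisms, corrected by $\sqrt{\mathrm{td}}$, identify the algebra $HH^*$ and its module $HH_*$ with $HT^*(Z)$ and $H^*(Z,\C)$ \cite{CRV}.
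\item The map induced on $HH_*$ by a kernel is the correspondence given by its Mukai vector $v=\ch\sqrt{\mathrm{td}}$ \cite{MS}. In particular it is defined over $\mathbb Q$. For an equivalence, it preserves the pairing $\langle x,y\rangle=\sum_j\sqrt{-1}^{\,j}\int x_j\,y$, where $x_j$ is the component of degree $j$ \cite[Proposition 5.44]{Huy}.
\end{enumerate}
Both hold with twists. Indeed, the Hochschild structure is computed on the formal neighborhood of the diagonal, where the two pullbacks of a $\mu_r$-gerbe are canonically isomorphic.

We use $\Phi$ to identify these structures for $X$ and $Y$, and write $HT^*$ and $H$ for both. Let $h$ be the operator which is $a-b$ on $H^{a,b}$; it is the same for $X$ and $Y$. For $\xi\in HT^*$, let $\bar\xi$ be the complex conjugate operator on $H$. For an element $x$ of degree $2$ in a graded algebra, let $\nu(x)$ be the largest $j$ with $x^j\neq0$.

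\subsection{Comparing the Lefschetz Actions}
Choose Ricci-flat K\"ahler metrics on $X$ and $Y$. Each gives a Lefschetz action of $\SL_2(\mathbb R)$ on $H$. Let $w_X$ and $w_Y$ be the actions of the standard Weyl element, and let $e_\pm\in\C^2$ be its eigenvectors.

\begin{lemma}\label{sl2}
Let $Z=X$ or $Y$.
\begin{enumerate}
\item The Lefschetz action fixes $\Omega$, and the induced action on $HT^*(Z)$ is by graded algebra automorphisms.
\item $HT^2(Z)$ is the sum of $H^2(Z,\OO)\otimes\mathrm{Sym}^2\C^2$, which consists of parallel classes, and a trivial representation.
\item There is a constant $\epsilon$, depending only on $n$ and $k$, such that $\epsilon\langle x,w_Z\bar y\rangle$ is a positive definite Hermitian form on the $k$-eigenspace of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Omega$ is primitive of middle degree. Commutators with the two Lefschetz operators exchange contraction with a vector and wedge product with the metrically dual $(0,1)$-form. So on polyvector forms the action is the pointwise action on $\wedge^*(T_Z\otimes\C^2)$. It commutes with harmonic projection, which gives (1). The weight $2$ part of $HT^2$ is $H^2(\OO)$, whose harmonic forms are parallel by Bochner's principle. This gives (2).

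By Weil's formula, the Hodge star on $H^{a,b}$ is $(-1)^{d(d+1)/2}\sqrt{-1}^{\,a-b}w_Z$, where $d=a+b$. For $d$ of fixed parity, $(-1)^{d(d+1)/2}$ is a constant multiple of $\sqrt{-1}^{\,d}$. So for a suitable $\epsilon$ the form in (3) is the $L^2$ inner product.
\end{proof}

The Mukai pairing is used in \cite{Abu1} to obtain invariance of signatures. We need a multiplicative version.

\begin{lemma}\label{cartan}
There is a one-parameter group $p^s$ $(s\in\mathbb R)$ of real automorphisms of $H$, fixing $\Omega$ and acting on $HT^*$ by graded algebra automorphisms, such that $w_Y=p^{-1/2}w_Xp^{1/2}$.
\end{lemma}

\begin{proof}
The real operator $p=w_X^{-1}w_Y$ compares the two inner products of Lemma \ref{sl2}(3), so it is diagonalizable with positive eigenvalues. It is an algebra automorphism, hence so is each $p^s$. Since $w_X^2=w_Y^2=(-1)^{h-n}$, we have $w_Xpw_X^{-1}=p^{-1}$. Thus $p^{-1/2}w_Xp^{1/2}=w_Xp=w_Y$.
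\end{proof}

By Lemma \ref{sl2}(2), the $(-1)$-eigenspace of $w_Z$ on $HT^2$ consists of the classes
\[x(b,b')=b\otimes e_+^2+b'\otimes e_-^2,\qquad b,b'\in H^2(Z,\OO).\]
The two summands are parallel and involve disjoint sets of exterior variables. Hence
\begin{equation}\label{nu}
\nu(x(b,b'))=\nu(b)+\nu(b'),
\end{equation}
where $2\nu(b)$ is the rank of the form $b$.

\begin{corollary}\label{symp}
If $X$ is symplectic, so is $Y$.
\end{corollary}

\begin{proof}
By \eqref{nu}, $Z$ is symplectic if and only if the $(-1)$-eigenspace of $w_Z$ contains a class with $\nu=n$. Apply Lemma \ref{cartan}.
\end{proof}

We record one formula. At a point, write a parallel $(0,2)$-form in a unitary coframe as $b=\sum_j\lambda_j\,d\bar z_{2j-1}\wedge d\bar z_{2j}$ with $\lambda_j>0$. The weight zero line in the representation generated by $b$ is spanned by
\[\kappa(b)=\sum_j\lambda_j(d\bar z_{2j-1}\otimes\partial_{2j}-d\bar z_{2j}\otimes\partial_{2j-1})\in H^1(T),\]
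and
\begin{equation}\label{kappa}
\kappa(b)\cdot\bar b=\sum_j\lambda_j^2\,(dz_{2j-1}\wedge d\bar z_{2j-1}+dz_{2j}\wedge d\bar z_{2j}).
\end{equation}

\subsection{The Class of a Point Object}
From here on we assume \eqref{star}. Put $V=HT^1(A)$, a space of dimension $2q$. Since $HT^1(W)=0$,
\[HT^2=HT^2_A\oplus HT^2_W,\qquad HT^2_A=(\wedge^2V)^G,\quad HT^2_W=HT^2(W)^G.\]

\begin{lemma}\label{stable}
The subspace $HT^2_A$ is stable under $p^s$ and under the Lefschetz action of $Y$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of operators on $H$ generated by $HT^2$ and its conjugate, and define $\mathfrak g_A$ and $\mathfrak g_W$ in the same way. The last two commute, so $\mathfrak g_A$ is an ideal of $\mathfrak g$. Write $h=h_A+h_W$ on $H\subset H^*(A)\otimes H^*(W)$.

Let $\sigma$ be an invariant symplectic form on $A$. Up to a nonzero factor and an additive constant, the commutator of wedge product with $\sigma$ and contraction with $\sigma^{-1}$ is the holomorphic degree on $H^*(A)$. Subtracting its conjugate gives $h_A\in\mathfrak g_A$. The generators of $\mathfrak g_A$ have eigenvalue $\pm2$ under $\mathrm{ad}\,h_A$, so $\mathfrak g_A$ is perfect.

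A derivation preserves every perfect ideal. The two groups in the statement are connected and normalize $\mathfrak g$, so they normalize $\mathfrak g_A$. Finally $HT^2\cap\mathfrak g_A=HT^2_A$, because $\mathfrak g_A$ commutes with $h_W$.
\end{proof}

\begin{proposition}\label{pure}
There are a class $b\in H^2(Y,\OO)\cap HT^2_A$ of rank $q$ and an invariant pair $(S,\delta)$ such that the point class $\pt_Y$ and the class $(b\bar b)^{q/2}\in H^*(Y)$ both lie in $[S]e^\delta\otimes H^*(W)$.
\end{proposition}

\begin{proof}
Every element of $\wedge^2V$ has $\nu\le q$. By \eqref{star}, $HT^2_A$ contains a $(-1)$-eigenvector of $w_X$ with $\nu=q$. By Lemmas \ref{cartan} and \ref{stable}, it contains such an eigenvector $x(b,b')$ of $w_Y$. Being stable under the Lefschetz action of $Y$, it also contains $b$, $x(b,b)$ and $x(b',b')$. Now \eqref{nu} gives $\nu(b)=\nu(b')=q/2$.

As an element of $\wedge^2V$, the class $b$ therefore has rank $q$. So $b^{q/2}$ spans $\wedge^q\mathfrak l$ for a subspace $\mathfrak l\subset V$ of dimension $q$. The two classes in the statement are real and lie in $b^{q/2}H$; for $\pt_Y$ this is Poincar\'e duality. Hence they are annihilated by $\mathfrak l\oplus\bar{\mathfrak l}$.

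The space $H^*(A)$ is the spinor module of $V\oplus\bar V=H^1(A,\C)\oplus H_1(A,\C)$. In a spinor module, the common kernel of a subspace of half dimension is either zero or spanned by a pure spinor. So both classes lie in $v_A\otimes H^*(W)$ for a pure spinor $v_A$.

Since $\pt_Y$ is a $G$-invariant rational Hodge class, we can take $v_A$ to be a rational Hodge class spanning a $G$-stable line. A rational pure spinor is a multiple of $[S]e^\delta$ for a real subtorus $S$ and some $\delta\in H^2(S,\mathbb Q)$. As $v_A$ is Hodge, $S$ is an abelian subvariety and $\delta\in NS(S)_{\mathbb Q}$. The leading term $[S]$ is effective, so $G$ fixes $v_A$.
\end{proof}

We keep this $b$ and this $(S,\delta)$ for the rest of the paper.

\section{Deformations of the Dual Orbifold}

\subsection{The Dual Orbifold}
The following holds for any invariant pair.

\begin{proposition}\label{dual}
There are a class $\alpha^\flat\in\Br(X^\flat)$ and an equivalence $T\colon\D(X^\flat,\alpha^\flat)\to\D(X,\alpha)$, induced by the product of the universal sheaf on $M\times A$ with the identity of $W$. The linear representations of $G$ on the tangent spaces of $M$ and $A$ are isomorphic, and $G_0$ acts faithfully on $W$.
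\end{proposition}

\begin{proof}
The space $M$ is nonempty: push forward a twisted line bundle of slope $\delta$ along a suitable isogeny onto $S$, and take a simple constituent \cite[Section 3]{Li}. Let $\mathfrak M$ be the stack of twisted sheaves $E\boxtimes\OO_w$ on $A\times W$ with $[E]\in M$ and $w\in W$. It is a $\mathbb G_m$-gerbe over $M\times W$. By invariance of $(S,\delta)$, the group $G$ acts on $\mathfrak M$, and the universal sheaf is equivariant. This sheaf is the kernel of an equivalence by \cite[Section 6]{Li}. Passing to equivariant categories gives $T$, with $\alpha^\flat$ inverse to the class of $[\mathfrak M/G]$.

As a representation of $G$, the space $HH^1$ is the sum of two copies of the tangent space of $A$, and also of two copies of that of $M$. So these two representations agree. In particular $G_0$ acts on $A$ by translations, and by minimality it acts faithfully on $W$.
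\end{proof}

Put $\Psi=T^{-1}\circ\Phi$, and choose a $\mu_r$-lift of $\alpha^\flat$, enlarging $r$ if needed. Then $H=H^*(M\times W)^G$ and $HT^2_A=HT^2(M)^G$, and the line spanned by $[S]e^\delta$ becomes the line spanned by $\pt_M$. Consequently
\begin{equation}\label{P}
P:=\bigl(H^2(M,\OO)\oplus H^1(M,T_M)\bigr)^G=\{\xi\in HT^2_A:\xi\cdot\pt_Y=0\}.
\end{equation}

\subsection{Deforming the Equivalence}
We recall three results. All Artinian rings below are local $\C$-algebras.

(D1) Deformations of a pair $(Z,\gamma)$, with $Z$ smooth projective with trivial canonical bundle, are unobstructed, with tangent space $H^2(\OO)\oplus H^1(T)$. This follows from the Bogomolov--Tian--Todorov theorem and the local freeness of Hodge bundles. The obstruction to lifting a kernel $K$ across a small extension with ideal $I$ lies in $\Ext^2(K,K)\otimes I$. If the extension of one of the two pairs is changed by $\xi$, the obstruction changes, up to sign, by the image of $\xi$ under $HH^2\to\Ext^2(K,K)$ \cite{Tod,HT}.

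(D2) The category $\mathcal C$ of twisted perfect complexes on a deformation over an Artinian ring $R$ is smooth and proper, even if the class of the gerbe is not torsion \cite{Toe}. By Goodwillie's theorem $HP_0(\mathcal C/R)=HP_0(\mathcal C_0)\otimes R$, where $\mathcal C_0$ is the closed fiber. The Hodge filtration $F^0$ is a direct summand compatible with base change \cite{Mat}. The \emph{Hodge locus} of $E_0\in\mathcal C_0$ is the vanishing locus of $\ch(E_0)\otimes1$ in $HP_0/F^0$. It depends only on the line spanned by $v(E_0)$.

(D3) Suppose $E_0$ lifts to $R/I$, where $I$ is killed by the maximal ideal. Then the image of $\ch(E_0)\otimes1$ in $HP_0/F^0$ is, up to sign, the image of the obstruction under the semiregularity map $\Ext^2(E_0,E_0)\to HH_{-2}(\mathcal C_0)$ \cite{Pri}; see also \cite{Per2}. This map sends the image of $\xi\in HH^2$ to $\xi\cdot v(E_0)$. In particular, an object can deform only within its Hodge locus, and $\xi$ is tangent to that locus if and only if $\xi\cdot v(E_0)=0$.

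The $G$-invariant complex structures on the real torus $M$ form a manifold with tangent space $H^1(T_M)^G$. The $\mu_r$-gerbe extends uniquely over infinitesimal deformations, and we may multiply it by the exponential of a $G$-invariant class in $H^2(\OO)$ of the deformed torus. Keeping $W$ fixed, we obtain a deformation of $(X^\flat,\alpha^\flat)$ over a smooth formal base $\Sigma$ with tangent space $P$.

\begin{proposition}\label{deform}
There is a deformation of $(Y,\beta)$ over $\Sigma$ to which $\Psi$ extends as an equivalence. Up to sign, its Kodaira--Spencer map is the inclusion $P\subset HT^2(Y)$.
\end{proposition}

\begin{proof}
Let $F_0$ be the pullback of $\Psi(\OO_y)$ to $M\times W$. By Proposition \ref{pure}, $v(F_0)=\pt_M\otimes v_W$. Tensor $F_0$ with a vector bundle on $M$ of the opposite twist, and let $E$ be the pushforward to $W$. Then $v(\OO_m\boxtimes E)$ is a nonzero multiple of $v(F_0)$, and $\OO_m\boxtimes E$ extends over $\Sigma$. So the Hodge locus of $F_0$ is all of $\Sigma$.

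Suppose the deformation and the kernel $K$ have been constructed to some order, and choose any extension of $(Y,\beta)$ to the next order. Since $\Ext^2(K,K)=HT^2$ on the closed fiber, the obstruction to extending the kernel is a class $o\in HT^2\otimes I$. Restrict the kernel along a section through $y$. This gives a lift of $F_0$ whose obstruction is the image of $o$. By (D3), $o\cdot\pt_Y=0$.

The annihilator of $\pt_Y$ in $HT^2(Y)$ is $H^2(\OO)\oplus H^1(T)$. So by (D1) we can change the extension of $(Y,\beta)$ to make $o$ vanish. A lift of an equivalence is an equivalence by Nakayama's lemma. The last assertion is (D1) in first order.
\end{proof}

\subsection{The Generic Fiber}
Consider the Hodge loci in $\Sigma$ of twisted sheaves on $M$, and the classical Hodge loci of the classes in $NS(Y)$. There are countably many. Choose an arc $\Spf R\to\Sigma$, with $R=\C[[t]]$, that lies in none of those different from $\Sigma$; a very general line in formal coordinates will do. Write $\M$, $\X^\flat$, $\Y$ for the resulting formal families and $\K$ for the kernel. We omit the twists from the notation and continue to write $\Psi$ for the equivalence. We freely replace $R$ by $\C[[t^{1/e}]]$, which does not affect the property of the arc.

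For a smooth formal scheme $\Z$ over $R$, let $\Z_\eta$ be its rigid generic fiber. Points of $\Z_\eta$ are sections of $\Z$ over finite extensions of $R$. The bounded derived category of twisted coherent sheaves on $\Z_\eta$ is obtained from that of $\Z$ by inverting $t$ in the morphism groups. Its objects split according to the connected components of their supports. For $\X^\flat$ we work $G$-equivariantly on $\M\times W$.

\begin{lemma}\label{torsion}
The class in $K_0$ of the special fiber of an object on $\Z$ depends only on its restriction to $\Z_\eta$.
\end{lemma}

\begin{proof}
Two models are related by a morphism whose cone is an iterated extension of shifts of sheaves killed by $t$. The derived special fiber of such a sheaf $F$ has cohomology $F$ in two adjacent degrees, so its class is zero.
\end{proof}

\begin{lemma}\label{finite}
Every twisted coherent sheaf on $\M_\eta$ has finite support.
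\end{lemma}

\begin{proof}
Choose an $R$-flat model, with special fiber $F_0$. By (D3) and the choice of the arc, $\ch(F_0)$ is annihilated by $P$. Being real, it is also annihilated by $\bar P$.

By \eqref{star} and Proposition \ref{dual}, there is a nondegenerate class $c\in H^2(M,\OO)^G$. Both $c$ and $\kappa(c)$ lie in $P$. By \eqref{kappa}, the commutator $[\kappa(c),\bar c]$ is a nonzero multiple of cup product with a K\"ahler class $\omega$. Hence $\omega\cdot\ch(F_0)=0$. The leading term of $\ch(F_0)$ is the class of an effective cycle, so this cycle has dimension $0$.
\end{proof}

\section{The Fibration on a Partner}\label{sec:fib}

In this section we prove Theorem \ref{fib}.

\subsection{The Support of the Kernel}
Pull $\K_\eta$ back to $\Y_\eta\times\M_\eta\times W$, and let $\Gamma\subset\Y_\eta\times\M_\eta$ be the image of its support, with the reduced structure. It is a $\bar G$-stable closed analytic subspace. Both projections are surjective, because $\Psi$ is an equivalence. Fix a section $m$ of $\M$ whose closed point has trivial stabilizer in $\bar G$, and let $\Gamma_m\subset\Y_\eta$ be the fiber of $\Gamma$ over $m$.

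\begin{lemma}\label{orbit}
Every fiber of $\Gamma\to\Y_\eta$ is a single $\bar G$-orbit, and $\Gamma_m$ is geometrically connected.
\end{lemma}

\begin{proof}
Let $F_y$ be the pullback of $\Psi(\OO_y)$ to $\M_\eta\times W$. The fiber over $y$ is the projection of the support of $F_y$. This is the support of the twisted complex $R\mathrm{pr}_{\M*}R\mathcal Hom(E,F_y)$, where $E$ is a generator of $\D(W,\alpha_W)$. It is finite by Lemma \ref{finite}. It is one orbit because $\Psi(\OO_y)$ is indecomposable.

Let $i$ be the inclusion of the fiber $[W/G_0]$ of $\X^\flat$ over $m$. Let $E$ be an indecomposable twisted vector bundle on $[W/G_0]$, defined over $\C$. Then $\Psi^{-1}(i_*E)$ is indecomposable on the generic fiber, so its support $Z_E\subset\Gamma_m$ is connected. If $\Hom(E,E')\ne0$, then $Z_E$ meets $Z_{E'}$.

Let $\OO(1)$ be the pullback of an ample line bundle on $W/G_0$. Since $G_0$ acts faithfully on $W$, any two bundles $E,E'$ both have nonzero maps to $E'(j)$ for $j\gg0$. So all the $Z_E$ lie in one connected component of $\Gamma_m$. They cover $\Gamma_m$: for $y\in\Gamma_m$, the object $Li^*\Psi(\OO_y)$ is nonzero, so it has a nonzero map to a shift of some $E$. The same argument applies after any finite extension of $R$.
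\end{proof}

Let $Z\subset\Y_\eta$ be the closed analytic subset over which the orbit is not free. It is disjoint from $\Gamma_m$.

\begin{lemma}\label{codim}
The subset $Z$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Suppose $Z$ contains a divisor. Its closure $\mathscr D\subset\Y$ is a relative Cartier divisor, whose special fiber $D$ is effective and nonzero. We show that $[D]$ pairs to zero with a strictly positive form.

The parallel form $b$ of Proposition \ref{pure} splits $T_Y$ orthogonally as $T'\oplus T''$, where $T''$ is its kernel and $T'$ has rank $q$. Let $\omega''$ be the part of the K\"ahler form along $T''$.

The restriction of $\K$ to $\mathscr D\times\{m\}\times W$ vanishes on the generic fiber. By Lemma \ref{torsion}, for every $a\in H^*(Y)$, the class in $H^*(M\times W)$ corresponding to $(1-e^{-[D]})a$ restricts to zero on $\{m\}\times W$. It is therefore orthogonal to $\pt_M\otimes H^*(W)$. By Proposition \ref{pure} and Poincar\'e duality,
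\begin{equation}\label{D1}
[D]\cdot(b\bar b)^{q/2}=0.
\end{equation}

Next, $\kappa=\kappa(b)\in H^1(Y,T_Y)$ lies in $HT^2_A$ by Lemma \ref{stable}, hence in $P$ by \eqref{P}. The class $[D]$ stays Hodge along the arc, hence along $\Sigma$. By Proposition \ref{deform}, $\kappa\cdot[D]=0$. The class $y=b^{q/2-1}\bar b^{q/2}(\omega'')^{n-q}$ has type $(n,n-2)$, so $[D]y=0$. Since $\kappa$ acts as a derivation, $[D](\kappa\cdot y)=0$. That is,
\begin{equation}\label{D2}
[D]\cdot(\kappa\cdot\bar b)(b\bar b)^{q/2-1}(\omega'')^{n-q}=0.
\end{equation}

View $(n-1,n-1)$-forms as Hermitian forms on the cotangent bundle. By \eqref{kappa}, a multiple of the form in \eqref{D2} is positive definite on $T'^*$ and zero on $T''^*$. If $n>q$, a multiple of $(b\bar b)^{q/2}(\omega'')^{n-q-1}$ is positive definite on $T''^*$ and zero on $T'^*$. Their sum is strictly positive, yet by \eqref{D1} and \eqref{D2} its integral over $D$ vanishes. This is a contradiction.
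\end{proof}

\subsection{Specializing the Fibration}
Theorem \ref{fib} is the special fiber of the following statement.

\begin{proposition}\label{formalfib}
After a finite extension of $R$, there are an \'etale $\bar G$-cover $\Y_1\to\Y$ and a smooth surjective equivariant morphism $f\colon\Y_1\to\M$ with connected fibers, such that $\Gamma$ is the image of $\Y_{1,\eta}$.
\end{proposition}

\begin{proof}
By Lemma \ref{orbit}, $\Gamma\to\Y_\eta$ is finite and $\Gamma/\bar G\to\Y_\eta$ is bijective. Since $\Y_\eta$ is normal, the latter map is an isomorphism. So $\Gamma$ is a $\bar G$-torsor away from $Z$.

Let $\Y_1$ be the normalization of $\Y$ in $\Gamma$, formed on affine opens, whose rings are regular and excellent. After a finite extension of $R$, Abhyankar's lemma shows that $\Y_1$ is unramified at the generic point of the special fiber. By Lemma \ref{codim} it is then unramified in codimension one, and by purity it is an \'etale $\bar G$-cover.

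A smooth proper formal group is the formal N\'eron model of its generic fiber \cite{BS}. So $\Y_{1,\eta}\to\M_\eta$ extends to $f\colon\Y_1\to\M$, which is equivariant and surjective on each connected component. Holomorphic $1$-forms on the special fiber $Y_1$ are parallel. The pullbacks of a basis of $1$-forms on $M$ are independent at a general point, hence everywhere. So $f$ is smooth, and its Stein factorization is \'etale over $\M$. Its fiber over $m$ is $\Gamma_m$, so all fibers are connected by Lemma \ref{orbit}.
\end{proof}

\section{Twisted Fourier--Mukai Partners}\label{sec:partners}

In this section and the next, $X$ is symplectic. By Corollary \ref{symp} so is $Y$, and both satisfy \eqref{star}.

\subsection{Freeness of the Action}

\begin{lemma}\label{lefschetz}
An automorphism of a product $F$ of hyperk\"ahler varieties which preserves a symplectic form has a fixed point.
\end{lemma}

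\begin{proof}
The automorphism permutes the factors \cite{Bea}, hence the components $\sigma_i$ of the form. So it permutes the basis of $H^*(F,\OO)$ given by the nonzero monomials in the $\bar\sigma_i$. These have even degree and $1$ is fixed, so the holomorphic Lefschetz number is positive.
\end{proof}

\begin{proposition}\label{free}
The group $\bar G$ acts freely on $M$. There is a product $F$ of hyperk\"ahler varieties such that $Y_1\to M$ becomes a product with fiber $F$ after base change by an isogeny.
\end{proposition}

\begin{proof}
Let $B\times F\to Y_1$ be a Galois \'etale cover, with $B$ abelian and $F$ a product of hyperk\"ahler varieties. The map to $M$ factors through a surjection $B\to M$. Theorem \ref{fib} with $X$ and $Y$ exchanged gives $\dim B\le q$, so $B\to M$ is an isogeny.

The fibers of $Y_1\to M$ are connected, so they are quotients of $F$ by free symplectic actions. By Lemma \ref{lefschetz} they are isomorphic to $F$, and $Y_1\times_MB=B\times F$. The stabilizer in $\bar G$ of a point of $M$ acts freely and symplectically on the fiber, so it is trivial by the same lemma.
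\end{proof}

Put $\N=\M/\bar G$. We now have smooth proper morphisms $\Y\to\N$ and $\X^\flat\to\N$ with connected fibers, and $\K_\eta$ is set-theoretically supported on the fiber product.

\subsection{Linearity over the Base}
The next argument is modeled on \cite{LO}.

\begin{lemma}\label{linear}
The kernel $\K_\eta$ is the pushforward of a kernel $\bar\K$ on $(\Y\times_\N\X^\flat)_\eta$, which induces an equivalence on every fiber.
\end{lemma}

\begin{proof}
Let $U\subset\N_\eta$ be an affinoid open with ring $C$. By the condition on supports, $\K_\eta$ restricts to an invertible kernel on $\Y_U\times\X^\flat_U$. Its derived endomorphism algebra $E$ is therefore that of the structure sheaf of the diagonal of $\Y_U$. Thus $H^{<0}(E)=0$ and $H^0(E)=C$.

The ideal of the diagonal in $C\widehat\otimes C$ acts nilpotently on the kernel, so it maps to zero in the reduced ring $H^0(E)$. Since $H^{<0}(E)=0$, the space of $C\widehat\otimes C$-algebra maps $C\to E$ is the set of such maps $C\to H^0(E)$, which is a point. As the fibrations are flat, such a map is the same as an expression of the kernel as a pushforward from $\Y_U\times_U\X^\flat_U$. By uniqueness, these local objects glue to $\bar\K$.

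The same applies to the inverse kernel. The two relative convolutions push forward to structure sheaves of diagonals, so they are themselves structure sheaves of diagonals. These identities restrict to the fibers.
\end{proof}

\begin{lemma}\label{constant}
For every section $s$ of $\N$, the twisted fiber $\Y_s$ is a constant family over $R$.
\end{lemma}

\begin{proof}
Let $\theta\in HH^2(\Y_s)$ be the Kodaira--Spencer class of the twisted family in the direction $d/dt$. Choose a formal model $\mathscr E$ of $\bar\K_s$. The fiber $\X^\flat_s=[W/G_0]$ is constant, together with its gerbe. So the pullback of $\mathscr E$ along $t\mapsto t+\varepsilon$, with $\varepsilon^2=0$, is a deformation of $\mathscr E$ in the direction $\theta$. By (D1), $\theta$ maps to zero in $\Ext^2(\mathscr E,\mathscr E)$.

As $\mathscr E_\eta$ is invertible, $\theta$ is killed by a power of $t$. But $\theta$ lies in an extension of $H^1(\Y_s,T)$ by $H^2(\Y_s,\OO)$, and these $R$-modules are free. Hence $\theta=0$. The classifying map from $\Spf R$ to the universal deformation space of the closed fiber thus has derivative zero, so it is constant.
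\end{proof}

\subsection{Proof of the Classification}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) are Proposition \ref{free}. For (3), let $\M'\to\M$ be multiplication by a sufficiently divisible integer. Then $\M'\to\N$ is a Galois \'etale cover, say with group $\Pi$. The pullback of $\X^\flat$ is $\M'\times[W/G_0]$, and its gerbe is an exterior product.

The pullback of $\Y$ has special fiber $M'\times F$. Since $F$ has no vector fields, the locus to which this trivialization extends is a closed formal subscheme of $\M'$. By Lemma \ref{constant} it contains every section, so the pullback is $\M'\times F$. Its gerbe is an exterior product because $F$ is simply connected, and the gerbe on $F$ is constant, again by Lemma \ref{constant}.

The pullback $\bar\K'$ of $\bar\K$ is now a family of invertible kernels on $F\times[W/G_0]$, parametrized by $\M'_\eta$. The self-extension groups of each member are those of $HT^*(F)$. So each member is simple, with $\Ext^{<0}=\Ext^1=0$. It is an isolated point in the moduli of complexes, and is therefore obtained by base change from an invertible kernel $K_0$ over $\C$.

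For a given $K_0$, cohomology and base change applied to $R\mathrm{pr}_{\M'*}R\mathcal Hom(K_0,\bar\K')$ shows that the locus where the member is isomorphic to $K_0$ is Zariski open. Since $\M'_\eta$ is irreducible, only one $K_0$ occurs. The zeroth cohomology sheaf of this complex is then a twisted line bundle. Extend it to a twisted line bundle $\mathscr L$ on the regular formal scheme $\M'$. Evaluation gives
\[(\mathscr L\boxtimes K_0)_\eta\cong\bar\K'.\]

Let $\pi\in\Pi$. Then $\pi^*K_0\cong K_0$, and line bundles on $\M'$ with isomorphic generic fibers are isomorphic. So $\Hom(\pi^*(\mathscr L\boxtimes K_0),\mathscr L\boxtimes K_0)$ is free of rank one over $R$, generated by an isomorphism. The descent datum of $\bar\K'$ at $\pi$ is $t^{a(\pi)}$ times such a generator. By the cocycle condition, $a\colon\Pi\to\mathbb Z$ is a homomorphism, so $a=0$.

The descent datum therefore extends to $\mathscr L\boxtimes K_0$. It is effective because there are no negative self-extensions. We obtain a kernel on $\Y\times_\N\X^\flat$ which is invertible on every fiber. Its special fiber defines $\Theta$. Its pushforward to $\Y\times\X^\flat$ has generic fiber $\K_\eta$, so the last assertion of the theorem follows from Lemma \ref{torsion}.
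\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
The listed pairs are partners by Proposition \ref{dual}. Conversely, apply Theorem \ref{main}. As $W$ is a point, $G_0=1$ by Proposition \ref{dual}, and $F$ is a point for dimension reasons. So $Y=N=X^\flat$. An invertible kernel on $N\times_NN$ is a shift of a twisted line bundle, so $\beta=\alpha^\flat$.
\end{proof}

\section{Holonomy}\label{sec:hol}

\subsection{Matching the Hyperk\"ahler Factors}
Write $F=F_1\times\dots\times F_l$, with $F_i$ hyperk\"ahler of dimension $2m_i$, and put $m=\sum m_i$. A symplectic form identifies the graded algebras $HT^*(F_i)$ and $H^*(F_i,\C)$. By theorems of Fujiki and Verbitsky (see \cite[Section 1]{Huy2}), $HT^2(F_i)$ has a nondegenerate quadratic form $q_i$ such that $x^{2m_i}$ is $q_i(x)^{m_i}$ times a fixed nonzero class. Moreover, $\nu(x)=m_i$ for every nonzero isotropic $x$.

\begin{proposition}\label{factors}
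The group $G_0$ preserves each hyperk\"ahler factor of $W$. There is a $\Pi$-equivariant bijection between the factors of $F$ and those of $W$ which preserves dimensions.
\end{proposition}

\begin{proof}
The kernel $K_0$ gives a $\Pi$-equivariant isomorphism of graded algebras
\begin{equation}\label{orb}
\bigotimes_iHT^*(F_i)\cong HH^*([W/G_0])=HT^*(W)^{G_0}\oplus\Bigl(\bigoplus_{g\neq1}HH^*(W,g)\Bigr)^{G_0}.
\end{equation}
Here $HH^*(W,g)$ is the Ext group from the kernel of the identity to the kernel of $g$, and the first summand is a subalgebra \cite{Per1}.

Number the $G_0$-orbits of factors of $W$ by $j=1,\dots,k$, and let $2d_j$ be the total dimension of the $j$th orbit. Let $c_j\in H^2(W,\OO)^{G_0}$ be the corresponding component of the conjugate of the symplectic form. Let $E_j\subset HT^2(W)^{G_0}$ be the three-dimensional Lefschetz representation generated by $c_j$, and put $E=\bigoplus E_j$.

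On $E$, the polynomial $x\mapsto x^{2m}$ is a nonzero multiple of $\prod_jQ_j^{d_j}$, where $Q_j$ is a nondegenerate quadratic form on $E_j$. By \eqref{orb} it is also a multiple of $\prod_i(q_i|_E)^{m_i}$. The $Q_j$ are irreducible. So each $q_i|_E$ is a nonzero multiple of some $Q_{j(i)}$, and
\[d_j=\sum_{j(i)=j}m_i.\]
If $j(i)=j$, the component of $c_j$ in $HT^2(F_i)$ is isotropic. It is nonzero, because $c_j$ is not in the radical of $Q_j$. The function $\nu$ is additive over tensor factors and $\nu(c_j)=d_j$, so all other components of $c_j$ vanish.

Put $c=\sum c_j$. We compute the rank of multiplication by $c^m$ in degree $2$ on both sides of \eqref{orb}.

On the left, $c^m$ is a nonzero multiple of $\prod_ix_i^{m_i}$, where each $x_i\in HT^2(F_i)$ is nonzero and isotropic. Choose $y_i\in HT^2(F_i)$ not orthogonal to $x_i$. The Fujiki relation gives $x_i^{m_i}y_i\neq0$. The classes $c^my_i$ have different multidegrees, so the rank is at least $l$.

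On the right, $c^m\in H^{2m}(W,\OO)$ kills $H^2(\OO)$ and $H^1(T)$ for degree reasons. It also kills $HH^*(W,g)$ for $g\ne1$. Indeed, this group is the cohomology of a complex supported on the fixed locus $W^g\neq W$, while $c^m$ comes from local cohomology at a point outside $W^g$. So the rank is at most $\dim H^0(W,\wedge^2T_W)^{G_0}=k$.

Thus $l\le k$, and $k$ is at most the number of factors of $W$. Exchanging $X$ and $Y$ shows that this number is at most $l$. Hence each orbit is a single factor, $i\mapsto j(i)$ is a bijection, and $d_{j(i)}=m_i$. The bijection is characterized by $c_{j(i)}\in HT^2(F_i)$, so it is equivariant.
\end{proof}

\subsection{The Holonomy Group}

\begin{proof}[Proof of Theorem \ref{hol}]
The identity component of $\mathrm{Hol}(X)$ is the product of the compact symplectic groups $\mathrm{Sp}(d_j)$ of the factors of $W$. The full group preserves the metric and the symplectic form. So it lies in the product of $\mathrm U(T_0A)$ with the extension of $\prod\mathrm{Sp}(d_j)$ by the permutations of factors of equal dimension. It is the preimage of the finite group through which $G$ acts on $T_0A$ and on the set of factors of $W$.

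In the same way, $\mathrm{Hol}(Y)$ is determined by the action of $\Pi$ on $T_0M'$ and on the set of factors of $F$, since $Y=(M'\times F)/\Pi$. By Propositions \ref{dual} and \ref{factors}, the actions of $G$ and of $\Pi$ both factor through $\bar G$, and the resulting actions of $\bar G$ are isomorphic. The two holonomy groups are therefore conjugate.
\end{proof}

\begin{thebibliography}{Abu26b}

\bibitem[Abu26a]{Abu1} R. Abuaf, \emph{Hirzebruch signature theorem on Hochschild homology, with applications to derived invariance of Hodge numbers}, arXiv:2609.08917.

\bibitem[Abu26b]{Abu2} R. Abuaf, \emph{Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, arXiv:2611.11708.

\bibitem[Bea83]{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983); and \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, Progr. Math. 39 (1983).

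\bibitem[BS95]{BS} S. Bosch and K. Schl\"oter, \emph{N\'eron models in the setting of formal and rigid geometry}, Math. Ann. 301 (1995).

\bibitem[CRV12]{CRV} D. Calaque, C. Rossi and M. Van den Bergh, \emph{C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}, Ann. of Math. 176 (2012).

\bibitem[CS07]{CS} A. Canonaco and P. Stellari, \emph{Twisted Fourier--Mukai functors}, Adv. Math. 212 (2007).

\bibitem[dJO22]{dJO} A. J. de Jong and M. Olsson, \emph{Point objects on abelian varieties}, arXiv:2209.05553.

\bibitem[Huy99]{Huy2} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).

\bibitem[Huy06]{Huy} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[HMS09]{HMS} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).

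\bibitem[HN11]{HN} D. Huybrechts and M. Nieper-Wi{\ss}kirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. 267 (2011).

\bibitem[HT10]{HT} D. Huybrechts and R. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem[Lan26]{Lan} T. Lane, \emph{Twisted derived equivalences between abelian varieties}, arXiv:2601.16871.

\bibitem[Lei26]{Lei} D. Leijnse, \emph{Varieties admitting a holomorphic symplectic form: LLV algebras and derived equivalences}, arXiv:2605.26398.

\bibitem[Li25]{Li} R. Li, \emph{Point objects and derived equivalences of twisted derived categories of abelian varieties}, arXiv preprint, November 2025.

\bibitem[LO]{LO} M. Lieblich and M. Olsson, \emph{Derived equivalences over base schemes and support of complexes}, arXiv preprint.

\bibitem[MS09]{MS} E. Macr\`i and P. Stellari, \emph{Infinitesimal derived Torelli theorem for K3 surfaces}, Int. Math. Res. Not. (2009).

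\bibitem[Mat20]{Mat} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).

\bibitem[Ols25]{Ols} M. Olsson, \emph{Twisted derived categories and Rouquier functors}, Int. Math. Res. Not. (2025), rnaf290.

\bibitem[Per21]{Per1} A. Perry, \emph{Hochschild cohomology and group actions}, Math. Z. 297 (2021).

\bibitem[Per26]{Per2} A. Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.

\bibitem[Pri24]{Pri} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

\bibitem[Rou11]{Rou} R. Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu 10 (2011).

\bibitem[Tae23]{Tae} L. Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).

\bibitem[Tod09]{Tod} Y. Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).

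\bibitem[To\"e12]{Toe} B. To\"en, \emph{Derived Azumaya algebras and generators for twisted derived categories}, Invent. Math. 189 (2012).

\end{thebibliography}
\end{document}
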